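\documentclass[12pt]{amsart}
\usepackage[text={440pt,660pt},centering]{geometry}
\usepackage{amssymb,esint,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\newcommand{\ah}{\overline{\mathbf{a}}}
\newcommand{\Lh}{\overline{L}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uH}{\underline{H}}
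\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\begin{document}

\title[Optimal rates for homogenization and linearization]{Optimal rates for homogenization and linearization of nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate at which homogenization commutes with linearization for uniformly convex integral functionals with a finite range of dependence. If the Lagrangian is smooth in the gradient and H\"older continuous in space, the error in the Dirichlet problem is of order $\ep$ for $d\geq3$ and $\ep|\log\ep|^{1/2}$ for $d=2$, both for the nonlinear equation and for its linearization around the solution. Every exponent below one is reached for $C^{2,1}$ Lagrangians. Periodic examples show that neither the $C^{2,1}$ condition nor the continuity in space can be dropped. The proof rests on optimal bounds for the nonlinear correctors, with almost Gaussian tails, which require no regularity in space and no spectral gap inequality.
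\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal summary of the results}

This paper is about the speed at which homogenization commutes with linearization for the equation
\begin{equation}\label{e.pde}
-\nabla\cdot D_pL(\nabla u,x)=0\quad\text{in }U\subseteq\R^d,\qquad d\geq2,
\end{equation}
where $L$ is a random Lagrangian, uniformly convex in $p$, with a finite range of dependence. Dal Maso and Modica~\cite{DM} showed that~\eqref{e.pde} homogenizes to an equation with a deterministic Lagrangian $\Lh(p)$. An algebraic rate was obtained by Armstrong and Smart~\cite{AS}; see also~\cite{AM}. Armstrong, Ferguson and Kuusi~\cite[Theorem 1.1]{AFK} then proved that the linearization of~\eqref{e.pde} around a solution homogenizes to the linearization of the homogenized equation. Their error is $\ep^\alpha$, where $\ep$ is the ratio of the length scales and $\alpha>0$ is small and not explicit. The extension to higher-order linearizations in~\cite{AFK2} has an error of the same kind.

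\smallskip

For linear equations the optimal rate is known~\cite{AKM,AKMbook,GO}. It is $\ep\mu(1/\ep)$, where
\[
\mu(r):=\log^{\frac12}(e+r)\quad\text{if }d=2,\qquad\mu(r):=1\quad\text{if }d\geq3.
\]
Fischer and Neukamm~\cite{FN} reached this rate for monotone equations and systems in the whole space, assuming a spectral gap inequality and small-scale regularity. On bounded domains they obtained its square root. Under spectral gap assumptions, Clozeau and Gloria~\cite{CG} treated operators with $p$-growth, and Hensel~\cite{H} proved optimal bounds on linearized correctors of every order. Hensel lists the optimal quantification of the commutation of homogenization and linearization as an open problem~\cite[Section 1.1]{H}. A finite range of dependence does not provide a spectral gap inequality. In that setting optimal estimates were announced in~\cite{AFK}, but we know of no proof, even for the correctors of~\eqref{e.pde}.

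\smallskip

We prove three results under a finite range of dependence. The first gives the rate $\ep\mu(1/\ep)$ for the Dirichlet problem for~\eqref{e.pde} and for its linearization, when $L$ is regular. The second gives optimal bounds on the correctors under exactly the hypotheses of~\cite{AFK}. The third shows that the first cannot hold under those hypotheses alone. If $L$ is only measurable in $x$, the exponent $\alpha$ must tend to zero as the ellipticity ratio grows, even when $L$ is periodic and smooth in $p$.

\smallskip

Several of the ideas come from the linear theory. That a suitable combination of gradient and flux is more local than either one is the basis of~\cite{AKM,GO}; this combination is the homogenization commutator of~\cite{DGO}. In our setting a gain of locality follows from~\cite[Theorem 1.1]{AFK}, and the maximum principle turns it into a short bootstrap. Derivatives of the correctors with respect to the slope play the same role here as in~\cite{FN,H}, but we estimate them by interpolation. Boundary layers are handled by duality, as in~\cite{Su} and~\cite[Chapter 6]{AKMbook}, together with a quantitative form of the div-curl lemma of Murat and Tartar.

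\subsection{Statement of the main results}

Fix $\gamma\in(0,1]$ and $\Lambda,\M_0\in[1,\infty)$. Our standing assumptions are those of~\cite{AFK}:
\begin{enumerate}
\item[(L1)] $L$ is measurable in $x$, and $|D_pL(0,x)|+\|D_p^2L(\cdot,x)\|_{C^{0,\gamma}(\R^d)}\leq\M_0$.
\item[(L2)] $I_d\leq D^2_pL\leq\Lambda I_d$.
\item[(P1)] $\F(U)$ and $\F(V)$ are $\P$-independent whenever $\dist(U,V)\geq1$.
\item[(P2)] $\P$ is invariant under $\Z^d$-translations.
\end{enumerate}
Here $\P$ is the law of $L$, and $\F(U)$ is generated by the variables $\int_UL(p,x)\varphi(x)\,dx$ with $p\in\R^d$ and $\varphi\in C_c^\infty(\R^d)$. Some results use the following further conditions, assumed to hold almost surely:
\begin{enumerate}
\item[(R)] For a fixed $\gamma'\in(0,1]$ and every $p\in\R^d$,
\[
(1+|p|)^{-1}[D_pL(p,\cdot)]_{C^{0,\gamma'}(\R^d)}+[D^2_pL(p,\cdot)]_{C^{0,\gamma'}(\R^d)}\leq\M_0.
\]
\item[(S$_k$)] For $2\leq j\leq k+1$, the map $p\mapsto D_p^jL(p,x)$ is $\M_0$-Lipschitz.
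\end{enumerate}
Condition (R) is~\cite[(6.1)]{AFK} with an arbitrary H\"older exponent, and (S$_1$) is the case $\gamma=1$ of (L1). We write $X\leq\O_s(\theta)$ if $\E[\exp((X_+/\theta)^s)]\leq2$.

\smallskip

Given a domain $U$ and boundary data $g$ and $f$, let $u^\ep,\bar u\in g+H^1_0(U)$ and $w^\ep,\bar w\in f+H_0^1(U)$ solve
\begin{align*}
\nabla\cdot D_pL(\nabla u^\ep,\tfrac x\ep)&=0,&\nabla\cdot D\Lh(\nabla\bar u)&=0,\\
\nabla\cdot(A^\ep\nabla w^\ep)&=0,&\nabla\cdot(\bar A\nabla\bar w)&=0
\end{align*}
in $U$, where $A^\ep:=D_p^2L(\nabla u^\ep,\frac\cdot\ep)$ and $\bar A:=D^2\Lh(\nabla\bar u)$. The errors are
\begin{align*}
\Err_0(\ep)&:=\|\nabla u^\ep-\nabla\bar u\|_{H^{-1}(U)}+\|D_pL(\nabla u^\ep,\tfrac\cdot\ep)-D\Lh(\nabla\bar u)\|_{H^{-1}(U)},\\
\Err_1(\ep)&:=\|\nabla w^\ep-\nabla\bar w\|_{H^{-1}(U)}+\|A^\ep\nabla w^\ep-\bar A\nabla\bar w\|_{H^{-1}(U)}.
\end{align*}
They control $\|u^\ep-\bar u\|_{L^2(U)}$ and $\|w^\ep-\bar w\|_{L^2(U)}$. The second is the quantity estimated in~\cite[Theorem 1.1]{AFK}.

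\begin{theorem}[Optimal rate for the linearized equation]\label{t.main}
Assume \emph{(R)} and \emph{(S$_1$)}. Let $U\subseteq B_1$ be a $C^3$ domain, $\M\geq1$ and $\ep\in(0,\frac12]$, and let $g,f$ be deterministic with $\|g\|_{C^3(\overline U)},\|f\|_{C^3(\overline U)}\leq\M$.
\begin{enumerate}
\item[(i)] For every $\eta>0$ there exist $s>0$ and $C<\infty$ such that
\[
\Err_0(\ep)+\Err_1(\ep)\leq\O_s(C\ep^{1-\eta}).
\]
\item[(ii)] If \emph{(S$_9$)} holds, there exist $s>0$, $C<\infty$ and a random variable $\X_\ep\leq\O_s(C)$, the same for all such $g$ and $f$, such that
\[
\Err_0(\ep)+\Err_1(\ep)\leq\X_\ep\,\ep\,\mu(1/\ep).
\]
\end{enumerate}
The constants depend only on $(d,\Lambda,\M_0,\gamma',\M,U)$ and, in \emph{(i)}, on $\eta$.
\end{theorem}

The rate in (ii) is optimal, because for quadratic $L$ the linearized equation is the equation itself. We have not tried to minimize the number of derivatives in (ii).

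\smallskip

To state the second result we recall the correctors (see~\cite{AFK,FN,GNO}). Stationarity always refers to $\Z^d$, and $\langle X\rangle:=\E\int_{[0,1]^d}X$. Let $\ell_\xi(x):=\xi\cdot x$. For each $\xi\in\R^d$ there is a solution $u_\xi=\ell_\xi+\phi_\xi$ of~\eqref{e.pde} in $\R^d$ such that $\nabla\phi_\xi$ is stationary, square integrable and has mean $\langle\nabla\phi_\xi\rangle=0$. We set
\[
G_\xi:=\nabla u_\xi,\qquad Q_\xi:=D_pL(G_\xi,\cdot),\qquad\text{so that}\quad\langle Q_\xi\rangle=D\Lh(\xi).
\]
A stationary, square integrable, divergence-free field $q$ with $\langle q\rangle=0$ has a skew-symmetric \emph{potential} $\sigma$. Its gradient is stationary with mean zero, and
\[
\nabla\cdot\sigma=q,\qquad\Delta\sigma=\curl q,
\]
where $(\nabla\cdot\sigma)_i=\sum_j\partial_j\sigma_{ij}$ and $(\curl q)_{ij}=\partial_jq_i-\partial_iq_j$. Let $\sigma_\xi$ be the potential of $Q_\xi-D\Lh(\xi)$ and put $\Phi_\xi:=(\phi_\xi,\sigma_\xi)$. Correctors and potentials are normalized to have zero average on $B_1$.

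\begin{theorem}[Optimal bounds on the correctors]\label{t.corr}
Under the standing assumptions alone, for every $s\in(0,2)$ and $\M\geq1$ there exists $C(s,\M,d,\gamma,\Lambda,\M_0)<\infty$ such that, for all $|\xi|\leq\M$ and $x\in\R^d$,
\[
\|\Phi_\xi\|_{L^2(B_1(x))}\leq\O_s\big(C\mu(|x|)\big).
\]
\end{theorem}

The last result explains the hypotheses of Theorem~\ref{t.main}. Note that a deterministic periodic Lagrangian satisfies (P1) and (P2).

\begin{theorem}[Obstructions to a better rate]\label{t.lower}
Let $d=2$, $\Lambda>1$, $\beta\in(0,1)$, $g=0$ and $f(x)=x_1$. There is a smooth domain $U$ with the following property. In each case below there is a periodic $L$, satisfying \emph{(L1)} and \emph{(L2)} for some $\M_0$, such that $\Err_1(\ep)\geq\ep^\beta$ along a sequence $\ep\to0$.
\begin{enumerate}
\item[(a)] $\beta>\gamma$. In this case $L$ can be chosen to satisfy \emph{(R)}.
\item[(b)] $\beta>2/(\sqrt\Lambda-1)$. In this case $L$ can be chosen so that $D^j_pL$ is bounded for every $j\geq2$.
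\end{enumerate}
\end{theorem}

Thus no exponent larger than $\min\{\gamma,2/(\sqrt\Lambda-1),1\}$ is possible under the hypotheses of~\cite{AFK}. Example (b) is built from the radial stretching used by Meyers~\cite{Me}, and $2+2/(\sqrt\Lambda-1)$ is the critical integrability exponent of Astala~\cite{Ast}.

\smallskip

Two questions remain open. We do not determine the best exponent when $\gamma<1$ or when (R) fails. Also, the tails in Theorem~\ref{t.main} are only stretched exponential, as in~\cite{FN}, whereas the suboptimal rate of~\cite{AFK} comes with optimal stochastic integrability.

\subsection{Outline of the paper}
Section~\ref{s.prelim} collects the results we use from~\cite{AFK} and two estimates for almost local random fields. Theorem~\ref{t.corr} is proved in Section~\ref{s.corr}. Section~\ref{s.slope} studies the dependence of the correctors on $\xi$. Theorems~\ref{t.main} and~\ref{t.lower} are proved in Sections~\ref{s.main} and~\ref{s.lower}.

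\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
We write $\|v\|_{\uL^q(U)}:=(\fint_U|v|^q)^{1/q}$, and $\|v\|_{\uH^{-1}(B_r)}$ for the supremum of $\fint_{B_r}v\varphi$ over $\varphi\in H^1_0(B_r)$ with $\|\nabla\varphi\|_{\uL^2(B_r)}\leq1$. A \emph{solution} is a weak solution of~\eqref{e.pde}. The difference of two solutions solves a linear, uniformly elliptic equation. It therefore obeys the maximum principle and the estimates of Caccioppoli, De Giorgi--Nash and Meyers; we denote the Meyers exponent by $p_0>2$. Bounds involving $\xi$ are uniform over $|\xi|\leq\M$, with $\M$ arbitrary. The assumptions are preserved when $L$ is translated by any $x\in\R^d$, so an estimate proved at the origin holds at every point with the same constants.

\smallskip

The norm $\|X\|_{(s)}:=\sup_{q\geq2}q^{-1/s}\E[|X|^q]^{1/q}$ is comparable to the least $\theta$ with $|X|\leq\O_s(\theta)$, and conditional expectations do not increase it. For $s\leq2$ and independent centered variables, we have~\cite[Theorem 3.1]{KC}
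\begin{equation}\label{e.indep}
\Big\|\sum_iX_i\Big\|_{(s)}\leq C(s)\Big(\sum_i\|X_i\|_{(s)}^2\Big)^{1/2}.
\end{equation}
Taking the maximum of $N$ variables costs a factor $C\log^{1/s}(2N)$.

\smallskip

We write $X\preceq\theta$ if $\|X\|_{(s)}\leq C\theta$ for some $s>0$ and $C<\infty$ which do not depend on the point, the length scales or the slope. They may depend on the auxiliary exponent $\eta>0$. This relation is stable under sums, products and powers. For a random field it is understood pointwise, and $X(x)\preceq\theta(x)$ implies $\|X\|_{L^q}\preceq\|\theta\|_{L^q}$ for $q<\infty$. Morrey's inequality on balls of radius $r\leq R$ shows that, for every $\eta>0$,
\begin{equation}\label{e.sup}
X\preceq\theta\ \text{ and }\ \nabla X\preceq\theta/r\ \text{ in }B_R\quad\implies\quad\sup_{B_R}|X|\preceq\theta(R/r)^\eta.
\end{equation}

\subsection{Results from the suboptimal theory}
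By~\cite[Proposition 2.5]{AFK}, $\Lh\in C^2$. We set $\ah_\xi:=D^2\Lh(\xi)$, which satisfies $I_d\leq\ah_\xi\leq\Lambda I_d$, and $\a_\xi:=D^2_pL(G_\xi,\cdot)$.

\begin{proposition}[\cite{AS,AFK}]\label{p.known}
For $t\in(0,d)$ and $\M\geq1$ there exist $\alpha>0$, $C<\infty$ and $1\leq\X\leq\O_t(C)$ such that the following holds for $R\geq\X$, $|\xi|\leq\M$ and $|e|=1$.
\begin{enumerate}
\item[(a)] Let $v,v'$ be solutions in $B_R$ with $\|\nabla v\|_{\uL^2(B_R)},\|\nabla v'\|_{\uL^2(B_R)}\leq\M$. Let $\X\leq r\leq r'\leq R$, and let $\nabla\cdot(D^2_pL(\nabla v,\cdot)\nabla w)=0$ in $B_{r'}$. Then $\|\nabla v\|_{\uL^2(B_r)}\leq C$ and
\[
\|\nabla(v-v')\|_{\uL^2(B_r)}\leq C\|\nabla(v-v')\|_{\uL^2(B_R)},\qquad\|\nabla w\|_{\uL^2(B_r)}\leq C\|\nabla w\|_{\uL^2(B_{r'})}.
\]
\item[(b)] $\|G_\xi\|_{\uL^2(B_R)}\leq C$ and $\osc_{B_R}\phi_\xi\leq CR^{1-\alpha}$.
\item[(c)] Let $R$ be a power of two, let $v\in\ell_\xi+H_0^1(B_R)$ be a solution and put $\b:=D_p^2L(\nabla v,\cdot)$. If $w\in\ell_e+H^1_0(B_R)$ solves $\nabla\cdot\b\nabla w=0$, then
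\[
\|w-\ell_e\|_{\uL^2(B_R)}+\|\b\nabla w-\ah_\xi e\|_{\uH^{-1}(B_R)}\leq CR^{1-\alpha}.
\]
\end{enumerate}
\end{proposition}

Part (a) is~\cite[Theorems 1.2 and 2.3, Proposition 4.3]{AFK} combined with the Poincar\'e inequality. Part (b) follows from~\cite[Theorem 1.3(i)]{AFK}, the Caccioppoli inequality and interpolation with the De Giorgi--Nash estimate. Part (c) is~\cite[Theorem 1.1]{AFK} for affine data, after Chebyshev's inequality and a union bound over $R$.

\subsection{Almost local random fields}
Let $\T_r(x)$ be the set of $\chi\in C^2_c(B_r(x))$ with $|\nabla^i\chi|\leq r^{-d-i}$ for $i\leq2$. Write $Y(\chi):=\int Y\chi$, and let $\E_{x,r}$ be the conditional expectation given $\F(B_r(x))$. For $\theta\in(0,2]$, we call a random field $Y$ \emph{$\theta$-local}, with constants $s\in(0,2]$ and $K$, if for all $x\in\R^d$, $r\geq1$ and $\chi\in\T_r(x)$,
\[
\big\|\|Y\|_{L^2(B_1(x))}\big\|_{(s)}\leq K,\qquad|\E Y(\chi)|+\|Y(\chi)-\E_{x,8r}Y(\chi)\|_{(s)}\leq Kr^{-\theta}.
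\]
The last norm is at most twice the distance from $Y(\chi)$ to any $\F(B_{8r}(x))$-measurable variable. If $Y$ is stationary and $\langle Y\rangle=0$, the bound on $\E Y(\chi)$ is automatic, since $\E Y$ is then the Laplacian of a periodic function.

\begin{lemma}\label{l.fluct}
Let $Y$ be $\theta$-local with $\theta\neq d/2$. Then, for $R\geq1$ and $\chi\in\T_R(x)$,
\[
\|Y(\chi)\|_{(s)}\leq CKR^{-\min\{\theta,d/2\}}.
\]
Only radii $r\leq R$ in the definition of locality are needed.
\end{lemma}

\begin{proof}
Let $\{\pi_{j,z}:z\in d^{-1}2^j\Z^d\}$ be a smooth partition of unity with $\pi_{j,z}$ supported in $B_{2^j}(z)$ and $|\nabla^i\pi_{j,z}|\leq C2^{-ij}$. For $1\leq2^j\leq R$, define
\[
Y_j(\chi):=\sum_z\E_{z,2^{j+3}}Y(\chi\pi_{j,z}).
\]
The sum has at most $C(R/2^j)^d$ nonzero terms, and $\chi\pi_{j,z}\in C(2^j/R)^d\,\T_{2^j}(z)$. Hence
\begin{equation}\label{e.Yj}
\|Y(\chi)-Y_j(\chi)\|_{(s)}\leq CK2^{-j\theta}.
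\end{equation}
Next, if $2^{j+1}\leq R$,
\[
Y_{j+1}(\chi)-Y_j(\chi)=\sum_{z,z'}\big(\E_{z',2^{j+4}}-\E_{z,2^{j+3}}\big)Y(\chi\pi_{j,z}\pi_{j+1,z'}).
\]
Each nonzero term is centered and $\F(B_{2^{j+5}}(z))$-measurable. Its norm is at most $CK(2^j/R)^d2^{-j\theta}$, by locality at the radii $2^j$ and $2^{j+1}$. By (P1) the terms split into a bounded number of independent families, so~\eqref{e.indep} gives
\[
\|Y_{j+1}(\chi)-Y_j(\chi)\|_{(s)}\leq CK2^{-j\theta}(2^j/R)^{d/2}.
\]
In the same way $\|Y_0(\chi)-\E Y(\chi)\|_{(s)}\leq CKR^{-d/2}$. Sum over $j$, and use~\eqref{e.Yj} for the largest $j$.
\end{proof}

Let $\Gamma$ be smooth away from the origin and homogeneous of degree $1-d$. Using a fixed dyadic partition of unity, write $\Gamma=\sum_{n\geq0}\Gamma_n$, with $\Gamma_0$ supported in $B_2$ and $\Gamma_n$ in $\{2^{n-1}<|y|<2^{n+1}\}$. Define
\[
I[\Gamma,Y](x):=\Gamma_0*Y(x)+\sum_{n\geq1}\big(\Gamma_n*Y(x)-\Gamma_n*Y(0)\big).
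\]
Put $\mu_\theta(r):=(1+r)^{1-\theta}$ if $\theta<1$, and $\mu_\theta:=\mu$ if $\theta>1$.

\begin{lemma}\label{l.pot}
Let $Y$ be $\theta$-local with $\theta\neq1$.
\begin{enumerate}
\item[(a)] We have $\big\|\|I[\Gamma,Y]\|_{L^2(B_1(x))}\big\|_{(s)}\leq CK\mu_\theta(|x|)$. If $\sup_y\|Y(y)\|_{(s)}\leq K$, the same bound holds for $\|I[\Gamma,Y](x)\|_{(s)}$.
\item[(b)] Suppose $Y=q-\ah\nabla\phi$, where $I_d\leq\ah\leq\Lambda I_d$ is constant, $\nabla\phi$ and $q$ are stationary and square integrable with mean zero, and $\nabla\cdot q=0$. Let $\sigma$ be the potential of $q$. Then, up to an additive constant, $(\phi,\sigma)=I[\Gamma_{\ah},Y]$, where the kernel $\Gamma_{\ah}$ is as above and depends smoothly on $\ah$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $\theta<3/2$. Put $\theta':=\min\{\theta,d/2\}$. The term $\Gamma_0*Y$ is harmless because $\Gamma_0\in L^1$, so it suffices to bound the series at a point $x$.

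If $2^n\geq|x|$, then $\Gamma_n(x-\cdot)-\Gamma_n(-\cdot)\in C|x|\T_{2^{n+2}}(0)$. By Lemma~\ref{l.fluct} these terms contribute $CK(1+|x|)^{1-\theta'}$ in total. If $2^n<|x|$, we use $\Gamma_n(x-\cdot)\in C2^n\T_{2^{n+1}}(x)$, which gives
\[
\|\Gamma_n*Y(x)\|_{(s)}+\|\Gamma_n*Y(0)\|_{(s)}\leq CK2^{n(1-\theta')}.
\]
Summing proves the claim, except when $d=2$ and $\theta>1$.

In that case, for $n\geq7$, replace $\Gamma_n*Y(x)$ by $Z_n-\E Z_n$, where $Z_n:=Y_{n-7}(\Gamma_n(x-\cdot))$. By~\eqref{e.Yj} and the bound on the mean, the error is at most $CK2^{n(1-\theta)}$, which is summable. We have $\|Z_n\|_{(s)}\leq CK$, and $Z_n$ depends only on $L$ in $\{2^{n-2}<|y-x|<2^{n+2}\}$. The $Z_n$ with $n$ in a given residue class modulo $5$ are thus independent, and~\eqref{e.indep} bounds the sum by $CK\mu(|x|)$. The same argument applies with $0$ in place of $x$.

\smallskip

(b) The pair $(\phi,\sigma)$ solves the constant-coefficient system
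\[
-\nabla\cdot\ah\nabla\phi=\nabla\cdot Y,\qquad\Delta\sigma=\curl(Y+\ah\nabla\phi).
\]
The symbol of its solution operator is smooth away from zero, smooth in $\ah$ and homogeneous of degree $-1$. Let $\Gamma_{\ah}$ be its kernel. Truncating the kernel at $n\leq N$ produces an error in the system which is the convolution of $Y$ with a function of $L^1$ norm $O(2^{-N})$. So $I[\Gamma_{\ah},Y]$ solves the same system. Both solutions have expected mean oscillation $o(R)$ on $B_R$, by (a) and by the ergodic theorem. The interior gradient estimate, applied first to the $\phi$-component of the difference and then to the $\sigma$-component, shows that the difference is constant.
\end{proof}

\section{Optimal bounds on the correctors}\label{s.corr}

In this section we prove Theorem~\ref{t.corr} by showing that the commutator
\[
\Xi_\xi:=Q_\xi-D\Lh(\xi)-\ah_\xi\nabla\phi_\xi
\]
is $\theta$-local for some $\theta>1$. We compare $u_\xi$ with the solution of a Dirichlet problem. The next lemma shows that their commutators are closer than their gradients.

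\begin{lemma}\label{l.gain}
Let $4r\leq R<8r$, let $v\in\ell_\xi+H^1_0(B_R)$ be a solution, and put
\[
z:=u_\xi-v,\qquad J:=Q_\xi-D_pL(\nabla v,\cdot),\qquad\omega:=R^{-1}\osc_{B_R}\phi_\xi.
\]
Then $\|\nabla z\|_{\uL^{p_0}(B_r)}\leq C\omega$. Moreover, let $\b$ be either $\a_\xi$ or $D^2_pL(\nabla v,\cdot)$, and let $\nabla\cdot\b\nabla w=0$ in $B_r$. Then, for $\chi\in\T_r(0)$, $|e|=1$ and $c\in\R$,
\begin{multline}\label{e.gain}
\Big|\int\chi\,e\cdot(J-\ah_\xi\nabla z)\Big|\leq\frac{C\omega}r\Big(\|w-\ell_e-c\|_{\uL^2(B_r)}+\|\b\nabla w-\ah_\xi e\|_{\uH^{-1}(B_r)}\Big)\\
+C\fint_{B_r}|\nabla w||\nabla z|\min\{|\nabla z|,1\}^\gamma.
\end{multline}
\end{lemma}

\begin{proof}
Since $z=\phi_\xi$ on $\partial B_R$, the maximum principle gives $\osc_{B_R}z\leq R\omega$. The first claim follows from the Caccioppoli and Meyers estimates. For the second, we use the identity
\[
e\cdot(J-\ah_\xi\nabla z)=\nabla w\cdot(J-\b\nabla z)-\nabla(w-\ell_e)\cdot J+(\b\nabla w-\ah_\xi e)\cdot\nabla z.
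\]
By (L1), $|J-\b\nabla z|\leq C|\nabla z|\min\{|\nabla z|,1\}^\gamma$, which accounts for the last term of~\eqref{e.gain}. The fields $J$ and $\b\nabla w-\ah_\xi e$ are divergence-free. After testing with $\chi$, the other two terms therefore become
\[
\int(w-\ell_e-c)\nabla\chi\cdot J-\int\Big(z-\fint_{B_r}z\Big)\nabla\chi\cdot(\b\nabla w-\ah_\xi e).
\]
We conclude with $|J|\leq\Lambda|\nabla z|$, the bounds on $\nabla\chi$ and $\nabla^2\chi$, and the Poincar\'e inequality.
\end{proof}

We note for later use that
\begin{equation}\label{e.approx}
\Xi_\xi(\chi)-\int\chi\,(J-\ah_\xi\nabla z)\quad\text{is $\F(B_{8r})$-measurable,}
\end{equation}
because it is a function of $v$ and of $L$ in $B_R$.

\begin{proof}[Proof of Theorem~\ref{t.corr}]
Fix $s\in(1,2)$. Choose $m>1$ with $m\geq d/2$ and $sm<d$, and apply Proposition~\ref{p.known} with $t=sm$, so that $\|\X^m\|_{(s)}\leq C$. Let $\mathrm H(\theta)$ be the statement
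\[
\Big\|R^{-1}\osc_{B_R(x)}\phi_\xi\Big\|_{(s)}\leq CR^{-\theta}\qquad\text{for all }x\in\R^d,\ R\geq1.
\]

\step{1} The initial estimate. By Proposition~\ref{p.known}(b), $\|G_\xi\|_{\uL^2(B_{2R})}\leq C(\X/R)^{d/2}$ if $R<\X$. The De Giorgi--Nash estimate then gives
\begin{equation}\label{e.bad}
R^{-1}\osc_{B_R}\phi_\xi\leq C(\X/R)^m\qquad\text{on }\{R<\X\}.
\end{equation}
Together with Proposition~\ref{p.known}(b), this proves $\mathrm H(\alpha)$; we may assume $\alpha<1/2$. We also have $\|\Xi_\xi\|_{L^2(B_1)}\leq C\X^m$.

\step{2} There is $\alpha'\in(0,\frac12)$ such that, for $\theta<1$, $\mathrm H(\theta)$ implies that $\Xi_\xi$ is $\min\{\theta+\alpha',m\}$-local, with exponent $s$.

Apply Lemma~\ref{l.gain} with $R$ a power of two. On $\{R\geq\X\}$, take $\b$ and $w$ from Proposition~\ref{p.known}(c). Choose $\beta\in(0,\gamma]$ with $2+2\beta\leq p_0$. Since $\|\nabla w\|_{\uL^2(B_R)}\leq C$ and $\omega\leq CR^{-\alpha}$ on this event, the right side of~\eqref{e.gain} is at most
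\[
C\omega R^{-\alpha}+C\omega^{1+\beta}\leq C\omega R^{-\alpha'},\qquad\alpha':=\alpha\beta.
\]
On $\{R<\X\}$, the left side of~\eqref{e.gain} is at most $C\omega\leq C(\X/R)^m$, by~\eqref{e.bad}. Its $\|\cdot\|_{(s)}$ norm is therefore at most $CR^{-\theta-\alpha'}+CR^{-m}$. The claim follows from~\eqref{e.approx}.

\step{3} Iteration. The De Giorgi--Nash estimate for $u_\xi$ gives
\[
\|\phi_\xi\|_{L^\infty(B_1(x))}\leq C+C\|\phi_\xi\|_{L^2(B_2(x))}.
\]
By Lemma~\ref{l.pot} and a maximum over $CR^d$ unit balls, if $\Xi_\xi$ is $\theta'$-local with $\theta'<1$, then $\mathrm H(\theta'')$ holds for every $\theta''<\theta'$. Thus $\mathrm H(\theta)$ implies $\mathrm H(\theta+\alpha'/2)$ as long as $\theta+\alpha'\leq1$. After finitely many steps, Step~2 shows that $\Xi_\xi$ is $\theta$-local for some $\theta>1$. Lemma~\ref{l.pot} now gives the theorem.
\end{proof}

The proof also shows that, for every $\eta>0$,
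\begin{equation}\label{e.osc}
\osc_{B_R(x)}\phi_\xi\preceq R^\eta\qquad(R\geq1).
\end{equation}

\section{Dependence of the correctors on the slope}\label{s.slope}

Throughout this section we assume (R) and (S$_1$), and $\eta>0$ is arbitrarily small.

\subsection{Pointwise estimates}
We first extend Proposition~\ref{p.known}(a) to small scales, as in~\cite[Section 6]{AFK}.

\begin{lemma}\label{l.lip}
For each $\M$ there exist $\beta>0$ and $\Y\preceq1$ with the following property. Let $R\geq2$, let $v,v'$ be solutions in $B_R$ with $\|\nabla v\|_{\uL^2(B_R)},\|\nabla v'\|_{\uL^2(B_R)}\leq\M$, and put $\b:=D^2_pL(\nabla v,\cdot)$. Then
\begin{equation}\label{e.lip}
\|\nabla v\|_{C^{0,\beta}(B_1)}\leq\Y,\qquad|\nabla v(0)-\nabla v'(0)|\leq\Y\|\nabla v-\nabla v'\|_{\uL^2(B_R)}.
\end{equation}
If $0<r\leq r'\leq R$ and $\nabla\cdot(\b\nabla z+F)=0$ in $B_{r'}$, then
\begin{equation}\label{e.lipF}
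\|\nabla z\|_{\uL^2(B_r)}\leq\Y\Big(\|\nabla z\|_{\uL^2(B_{r'})}+\sum_{j\geq0,\ 2^{-j}r'\geq r}\|F\|_{\uL^2(B_{2^{-j}r'})}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Proposition~\ref{p.known}(a) gives $\|\nabla v\|_{L^2(B_2)}\leq C\X^{d/2}$. By (R) and the interior $C^{1,\beta}$ estimate~\cite[Proposition A.3]{AFK}, $\|\nabla v\|_{C^{0,\beta}(B_1)}\leq C\X^{d/2}$. So $\b$, and the coefficients of the equation for $v-v'$, have H\"older norm at most $C\X^{d/2}$ in $B_1$. We use Proposition~\ref{p.known}(a) above the scale $\X$, compare volumes between the scales $\X$ and $1$, and use the Schauder estimate below the unit scale. The Schauder constant is polynomial in the H\"older norm. This proves~\eqref{e.lip}, and~\eqref{e.lipF} for $F=0$, with $\Y=C\X^C$.

For general $F$, let $z_j$ solve $\nabla\cdot\b\nabla z_j=0$ in $B_{2^{-j}r'}$ with the boundary values of $z$. In that ball, the $\uL^2$ norm of $\nabla(z-z_j)$ is at most that of $F$. Apply the case $F=0$ to $z_0$ and to each $z_{j+1}-z_j$, and sum.
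\end{proof}

By Proposition~\ref{p.known}(b), the lemma applies to $v=u_\xi$ with $R$ as large as we like.

\begin{lemma}\label{l.smooth}
Assume \emph{(S$_k$)}. For some $s>0$, the maps $\xi\mapsto G_\xi(x)$ and $\xi\mapsto Q_\xi(x)$ are bounded in $C^{k,1-\eta}(B_\M)$ with respect to the norm $\|\cdot\|_{(s)}$, uniformly in $x$. Moreover, $\Lh\in C^{2,1}_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
Let $\Delta_h^j$ be the $j$th finite difference in $\xi$, with step $|h|\leq\frac12$. We show by induction that
\begin{equation}\label{e.diff}
|\Delta^j_hG_\xi|+|\Delta_h^jQ_\xi|\preceq|h|^{j-\eta}\qquad\text{for }1\leq j\leq k+1.
\end{equation}
By the classical characterization of H\"older spaces by finite differences, which holds for maps into a Banach space, \eqref{e.diff} implies a local $C^{j-1,1-\eta}$ bound.

Apply~\eqref{e.lip} to $u_{\xi+h}$ and $u_\xi$, and let $R\to\infty$. The Caccioppoli inequality and Proposition~\ref{p.known}(b) give $q_h:=G_{\xi+h}-G_\xi\preceq|h|$. This proves the case $j=1$.

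Suppose~\eqref{e.diff} holds for some $j\leq k$. Then $q_h$ is a polynomial in $h$ without constant term, up to an error $\preceq|h|^{j-\eta}$. By (S$_k$),
\[
Q_{\xi+h}-Q_\xi-\a_\xi q_h=\sum_{i=2}^j\frac1{i!}D_p^{i+1}L(G_\xi,\cdot)\,q_h^{\otimes i}+O(|q_h|^{j+1}).
\]
The sum starts at $i=2$. So the right side is a polynomial of degree at most $j$ in $h$, up to an error $\preceq|h|^{j+1-\eta}$. Taking the difference of order $j+1$ removes the polynomial:
\[
\Delta_h^{j+1}Q_\xi=\a_\xi\nabla z+F,\qquad z:=\Delta_h^{j+1}\phi_\xi,\qquad F\preceq|h|^{j+1-\eta}.
\]
The left side is divergence-free. Take $r'=|h|^{-N}$ and $r=|h|^N$, with $N$ large. The Caccioppoli inequality and~\eqref{e.osc} give $\|\nabla z\|_{\uL^2(B_{r'})}\preceq|h|^{j+1-\eta}$. By~\eqref{e.lipF}, the same bound holds in $B_r$ up to a factor $|\log|h||$. The H\"older bound in~\eqref{e.lip} gives $|\nabla z(0)|\leq\|\nabla z\|_{\uL^2(B_r)}+C\Y r^\beta$. Since $\eta$ is arbitrary, the induction is complete.

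Set
\[
P_\xi:=\partial_\xi G_\xi,\qquad S_\xi:=\partial_\xi Q_\xi=\a_\xi P_\xi.
\]
The columns of $P_\xi$ are stationary gradients and those of $S_\xi$ are divergence-free, with $\langle P_\xi\rangle=I_d$ and $\langle S_\xi\rangle=\ah_\xi$. The orthogonality of such fields gives
\[
\ah_\xi-\ah_{\xi'}=\big\langle P_\xi^t(\a_\xi-\a_{\xi'})P_{\xi'}\big\rangle.
\]
As $P_\xi\preceq1$ and $\a_\xi-\a_{\xi'}\preceq|\xi-\xi'|$, the map $\xi\mapsto\ah_\xi$ is locally Lipschitz.
\end{proof}

The potential depends linearly and boundedly on the field. Hence $\xi\mapsto\Phi_\xi$ is $C^k$ with values in $L^2(\P;H^1_{\mathrm{loc}})$. For a unit vector $e$, the pair $\partial_e\Phi_\xi$, where $\partial_e:=e\cdot\partial_\xi$, consists of the potentials of $(P_\xi-I_d)e$ and $(S_\xi-\ah_\xi)e$.

\subsection{Growth and localization of the linearized correctors}

\begin{proposition}\label{p.growth}
We have $\Phi_\xi(x)\preceq\mu(|x|)$ and $\partial_\xi\Phi_\xi(x)\preceq(1+|x|)^\eta$. If \emph{(S$_9$)} holds, then for $0\leq j\leq3$,
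\[
\sup_{|\xi|\leq\M}|\partial^j_\xi\Phi_\xi(x)|\preceq\mu(|x|),\qquad\sup_{|\xi|\leq\M}\big(|\partial_\xi^jG_\xi(x)|+|\partial_\xi^jQ_\xi(x)|\big)\preceq1.
\]
\end{proposition}

\begin{proof}
We now have $\Xi_\xi\preceq1$ pointwise, so the first bound follows from Section~\ref{s.corr} and Lemma~\ref{l.pot}.

\step{1} Suppose $\Xi_\xi$ is $\theta$-local, locally uniformly in $\xi$, for some $\theta\in(1,2)$. We show that $\Xi':=(S_\xi-\ah_\xi P_\xi)e$ is $(\theta/2-\eta)$-local.

By Lemma~\ref{l.smooth}, for $h\in(0,1]$,
\[
\Xi'-\frac{\Xi_{\xi+he}-\Xi_\xi}h-\frac{\ah_{\xi+he}-\ah_\xi}h\nabla\phi_{\xi+he}\preceq h^{1-\eta}.
\]
For $\chi\in\T_r(x)$, \eqref{e.osc} gives $\int\chi\nabla\phi_{\xi+he}\preceq r^{\eta-1}$. Therefore
\[
\Xi'(\chi)-\E_{x,8r}\Xi'(\chi)\preceq h^{-1}r^{-\theta}+r^{\eta-1}+h^{1-\eta}.
\]
The choice $h=r^{-\theta/2}$ proves the claim. Lemma~\ref{l.pot} then yields
\begin{equation}\label{e.psi}
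\partial_e\Phi_\xi(x)\preceq(1+|x|)^{1-\theta/2+\eta}.
\end{equation}

\step{2} Under the same hypothesis, $\Xi_\xi$ is $(1+\theta/2-2\eta)$-local.

Apply Lemma~\ref{l.gain} with $\gamma=1$, $\b=\a_\xi$ and $w=\ell_e+\partial_e\phi_\xi$. Then $\b\nabla w-\ah_\xi e=\nabla\cdot\partial_e\sigma_\xi$. By~\eqref{e.osc} and~\eqref{e.psi}, the first term on the right of~\eqref{e.gain} is $\preceq r^{\eta-1}r^{\eta-\theta/2}$. By H\"older's inequality and $\nabla w\preceq1$, the second is $\preceq r^{2\eta-2}$. We conclude by~\eqref{e.approx}.

The iterates of $\theta\mapsto1+\theta/2$ converge to $2$. So $\Xi_\xi$ is $\theta$-local for every $\theta<2$, and~\eqref{e.psi} gives the second bound of the proposition.

\step{3} Assume (S$_9$). By Lemma~\ref{l.smooth}, the maps $\xi\mapsto\ah_\xi$ and $\xi\mapsto\Xi_\xi(x)$ are bounded in $C^{8,1-\eta}$. For $\chi\in\T_r(x)$, the map
\[
\xi\mapsto\Xi_\xi(\chi)-\E_{x,8r}\Xi_\xi(\chi)
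\]
is thus bounded in $C^{8,1-\eta}$ and has size $\preceq r^{\eta-2}$. By interpolation, its $j$th derivative is $\preceq r^{-(2-\eta)(1-j/(9-\eta))}$. Since $2(1-\frac49)>1$, the fields $\partial^j_\xi\Xi_\xi$ with $j\leq4$ are $\theta$-local for some $\theta>1$.

Now differentiate the series $I[\Gamma_{\ah_\xi},\Xi_\xi]$ term by term. Each derivative of order at most $4$ is a finite sum of series covered by Lemma~\ref{l.pot}(a), and these converge locally uniformly in $\xi$. Hence $\partial^j_\xi\Phi_\xi(x)\preceq\mu(|x|)$ for $j\leq4$. The bounds on the suprema follow from Morrey's inequality in the variable $\xi$.
\end{proof}

Under (S$_1$) alone we have no useful bound on $\partial^2_\xi\Phi_\xi$. The next lemma replaces it.

\begin{lemma}\label{l.strong}
For $r\geq1$, we have $|P_\xi(x)-\E_{x,r}P_\xi(x)|+|S_\xi(x)-\E_{x,r}S_\xi(x)|\preceq r^{\eta-1}$.
\end{lemma}

\begin{proof}
Take $x=0$ and $r\geq8$. Let $v\in\ell_\xi+H^1_0(B_r)$ be a solution and $\b:=D^2_pL(\nabla v,\cdot)$. For $y\in B_{r/2}$, apply~\eqref{e.lip} in $B_{r/4}(y)$, together with the maximum principle, the Caccioppoli inequality and~\eqref{e.osc}. This gives
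\[
|\b(y)-\a_\xi(y)|\leq C|\nabla v(y)-G_\xi(y)|\preceq r^{\eta-1}.
\]
Here the required bound on $\|G_\xi\|_{\uL^2(B_{r/4}(y))}$ may fail if the minimal scale at $y$ exceeds $r/4$. The indicator of that event is $\preceq r^{-1}$, and on it we use the first bound in~\eqref{e.lip}.

Let $w\in\ell_e+H_0^1(B_{r/2})$ solve $\nabla\cdot\b\nabla w=0$. The function $z:=\ell_e+\partial_e\phi_\xi-w$ satisfies $\nabla\cdot(\b\nabla z+F)=0$ with $F:=(\a_\xi-\b)P_\xi e\preceq r^{\eta-1}$. Its boundary values have supremum $\preceq r^\eta$, by Proposition~\ref{p.growth} and~\eqref{e.sup}. Split $z$ into an element of $H^1_0(B_{r/2})$ and a solution of the homogeneous equation. The energy estimate, the maximum principle and the Caccioppoli inequality give $\|\nabla z\|_{\uL^2(B_{r/4})}\preceq r^{\eta-1}$.

By~\eqref{e.lipF}, $\|\nabla z\|_{\uL^2(B_\rho)}\preceq r^{2\eta-1}$ for $\rho=r^{-N}$ and any fixed $N$. By the Schauder estimate, $P_\xi$ has H\"older norm $\preceq1$ in $B_{1/2}$. For $N$ large, $P_\xi(0)e$ and $S_\xi(0)e$ are therefore within $\preceq r^{2\eta-1}$ of $\fint_{B_\rho}\nabla w$ and $\b(0)\fint_{B_\rho}\nabla w$. These are $\F(B_r)$-measurable.
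\end{proof}

\section{Optimal homogenization of the linearized equation}\label{s.main}

This section contains the proof of Theorem~\ref{t.main}.

\subsection{Setup}
Put $\lambda:=\ep\mu(1/\ep)$ and $\varrho(x):=\dist(x,\partial U)$. We treat both parts of the theorem at once by adjusting the meaning of $X\preceq\theta$. In case (i) it will mean that $X\preceq\ep^{-\eta}\theta$, in the earlier sense, for every $\eta>0$. In case (ii) it will mean that $|X|$ is bounded by a random variable $\preceq\theta$ which does not depend on $(g,f)$. The rules for $\preceq$ are unchanged. In case (ii), the data enter only through the suprema in Proposition~\ref{p.growth} and through deterministic estimates. We write $O(\ep)$ for fields which are $\preceq\ep$.

Since $\Lh\in C^{2,1}_{\mathrm{loc}}$, classical theory~\cite[Chapters 6, 9 and 13--15]{GT} gives
\[
\|\bar u\|_{C^2(\overline U)}+\|\bar A\|_{C^{0,1}(\overline U)}+\|\bar w\|_{W^{2,q}(U)}\leq C(q)\qquad\text{for every }q<\infty.
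\]
Define
\[
\|X\|_*:=\sup\Big\{\int_UX\cdot F\,:\,F\in H^1(U)\cap L^\infty(U),\ \|F\|_{H^1(U)}\leq1\Big\},
\]
and write $X\simeq X'$ if $\|X-X'\|_*\preceq\lambda$. This norm dominates the $H^{-1}(U)$ norm. The relation $\simeq$ is preserved under multiplication by functions bounded in $W^{1,2d}(U)$, such as $\bar A$ and $\nabla\bar w$. The theorem asserts that the four differences in $\Err_0$ and $\Err_1$ are $\simeq0$.

For some $q>2$, the space $H^1(U)$ embeds into $L^q(U)$ and, uniformly for small $t$, into $L^q(\{\varrho=t\})$. Apply H\"older's inequality on these level sets. For nonincreasing $m$ and $i\in\{1,2\}$, we obtain
\begin{equation}\label{e.trace}
X\preceq m(\varrho)\text{ in }U\quad\implies\quad\sup_{\|F\|_{H^1(U)}\leq1}\|XF\|_{L^i(U)}\preceq\|m\|_{L^i(0,1)}.
\end{equation}
Fix a cutoff $\zeta\in C_c^\infty(U)$ with $0\leq\zeta\leq1$, $\zeta=1$ on $\{\varrho\geq\lambda\}$ and $|\nabla\zeta|\leq C/\lambda$.

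\subsection{The modulated correctors}
Extend $\nabla\bar u$ to a bounded Lipschitz map $\xi(x)$ on $\R^d$. Let $\rho_\ep$ be a standard mollifier at scale $\ep$. For a field $X_\xi(y)$, set
\[
\widehat X(x):=\int\rho_\ep(\xi(x)-\xi')\,X_{\xi'}(x/\ep)\,d\xi'.
\]
The mollification allows us to use the chain rule. We abbreviate $\widehat G,\widehat Q,\widehat P,\widehat S$ by $G,Q,P,S$, and put $A:=D^2_pL(G,\frac\cdot\ep)$. By Lemma~\ref{l.smooth},
\begin{equation}\label{e.const}
Q=D_pL(G,\tfrac\cdot\ep)+O(\ep),\qquad S=AP+O(\ep).
\end{equation}
A \emph{corrector pair of order $j$} is a pair $(V,W)=(\widehat{\partial^jG},\widehat{\partial^jQ})$, where $\partial^j$ is a partial derivative of order $j$ in $\xi$. We allow $j\leq1$ in case (i) and $j\leq2$ in case (ii). Its \emph{mean} $(\bar V,\bar W)$ is the same derivative of $\xi\mapsto(\xi,D\Lh(\xi))$, evaluated at $\xi(x)$. The mean is Lipschitz.

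\begin{lemma}\label{l.pairs}
Every corrector pair satisfies $|V|+|W|+|\curl V|+|\nabla\cdot W|\preceq1$, $V\simeq\bar V$ and $W\simeq\bar W$. Moreover, in $U$,
\[
V-\bar V=\nabla\Psi+E,\qquad W-\bar W=\nabla\cdot T+E',
\]
where $T$ is skew-symmetric, $|\Psi|+|T|\preceq\lambda$ and $|E|+|E'|\preceq\lambda^{1/2}$. For $j=0$ we have $|E|+|E'|\preceq\lambda$.
\end{lemma}

\begin{proof}
For fixed $\xi$, the field $\partial^jG_\xi$ is curl-free and $\partial^jQ_\xi$ is divergence-free. So only the derivative of $\xi(x)$ contributes to $\curl V$ and $\nabla\cdot W$, and the first bound follows from Lemma~\ref{l.smooth} and Proposition~\ref{p.growth}. In case (i) with $j=1$, we use here that the mollification at scale $\ep$ of a $C^{0,1-\eta}$ map has derivative of size $\ep^{-\eta}$.

We also observe that
\begin{equation}\label{e.weak}
X\preceq1,\quad X=\nabla\cdot\Theta+\Theta_0,\quad|\Theta|+|\Theta_0|\preceq\lambda\quad\implies\quad X\simeq0.
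\end{equation}
Indeed, $\int XF=\int(1-\zeta)XF+\int\zeta\Theta_0F-\int\Theta\cdot\nabla(\zeta F)$, and~\eqref{e.trace} bounds the terms supported in the boundary layer.

\step{1} Suppose we are in case (ii), or that $j=0$. Take $(\Psi,T):=\ep\,\widehat{\partial^j\Phi}$. Up to $O(\ep)$, the chain rule shows that $E$ and $E'$ are products of $\ep\,\widehat{\partial_\xi\partial^j\Phi}$ with $\nabla\xi(x)$. By Proposition~\ref{p.growth}, all of $\Psi,T,E,E'$ are $\preceq\lambda$, and~\eqref{e.weak} applies.

\step{2} Suppose we are in case (i) with $j=1$. Let $\vartheta\in C^\infty_c(B_2)$ equal $1$ on $B_1$, and let $Y$ be $\vartheta(V-\bar V)$ or $\vartheta(W-\bar W)$. We claim that
\begin{equation}\label{e.mod}
Y(\chi)\preceq\ep/r\qquad\text{for }\chi\in\T_r(x),\ \ep\leq r\leq10.
\end{equation}
By Lemma~\ref{l.fluct}, it suffices to check that $Y(\ep\,\cdot)$ is $(1-\eta)$-local at radii up to $10/\ep$. The bound involving conditional expectations follows from Lemma~\ref{l.strong}, since $\xi(x)$ is deterministic. For the mean, freeze $\xi(x)$ and the test function on each cube of $\ep\Z^d$. This costs $C\ep^{1-\eta}+C\ep/r$, and what remains is $O(\ep)$ because $\langle P_\xi\rangle=I_d$ and $\langle S_\xi\rangle=\ah_\xi$.

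Let $\mathsf N$ be the fundamental solution of $\Delta$. We have
\[
Y=\nabla(\mathsf N*\nabla\cdot Y)+\nabla\cdot(\mathsf N*\curl Y).
\]
Split $\nabla\mathsf N$ into a piece supported in $B_{2\ep}$ and dyadic pieces at scales $r\geq\ep$. By~\eqref{e.mod}, each piece contributes $\preceq\ep$ to $\Theta:=\nabla\mathsf N*Y$. Hence $\Theta\preceq\ep$ in $U$. This bounds both potentials in the last display. Since $\Theta$ is a matrix field whose divergence is $Y$, \eqref{e.weak} gives $Y\simeq0$.

For $Y=\vartheta(V-\bar V)$, take $\Psi:=\mathsf N*\nabla\cdot Y$ and $E:=\nabla\cdot(\mathsf N*\curl Y)$. The piece of $\nabla\mathsf N$ at scale $r$ contributes $\preceq r$ to $E$, because $\curl Y\preceq1$. It also contributes $\preceq\ep/r$, by~\eqref{e.mod} after an integration by parts. Summing $\min\{r,\ep/r\}$ gives $E\preceq\ep^{1/2}$. For $Y=\vartheta(W-\bar W)$, take $T:=\mathsf N*\curl Y$ and $E':=\nabla(\mathsf N*\nabla\cdot Y)$, and argue in the same way.
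\end{proof}

We call $(D,D')$ an \emph{error pair} if $\|(D,D')\|_{L^2(U)}\preceq\lambda^{1/2}$ and, for some $p_0>2$,
\[
\|(D,D')\|_{L^{p_0}(U)}+\|\curl D\|_{L^4(U)}+\|\nabla\cdot D'\|_{L^4(U)}\preceq1.
\]

\begin{lemma}[A div-curl estimate]\label{l.divcurl}
For every corrector pair and every error pair,
\begin{equation}\label{e.dc}
(V-\bar V)\cdot D'\simeq0,\qquad(W-\bar W)\cdot D\simeq0.
\end{equation}
In particular,
\begin{equation}\label{e.dc2}
D'-\bar AD\simeq P^t(D'-AD).
\end{equation}
\end{lemma}

\begin{proof}
For $\|F\|_{H^1(U)}\leq1$, the integral $\int_UF(V-\bar V)\cdot D'$ equals
\[
\int_UF\big((1-\zeta)(V-\bar V)+\zeta E-\Psi\nabla\zeta\big)\cdot D'-\int_U\zeta\Psi\nabla F\cdot D'-\int_U\zeta F\Psi\,\nabla\cdot D'.
\]
The first term is $\preceq\lambda^{1/2}\lambda^{1/2}$, by the Cauchy--Schwarz inequality and~\eqref{e.trace}. The other two are $\preceq\lambda$ by H\"older's inequality, since $\|\Psi\|_{L^q}\preceq\lambda$ for every $q<\infty$. The second estimate in~\eqref{e.dc} is proved in the same way. There, the skew-symmetry of $T$ ensures that only $\curl D$ appears after the integration by parts.

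For the pairs of order one, \eqref{e.dc} says that $D'-\bar AD\simeq P^tD'-S^tD$. Now use~\eqref{e.const}.
\end{proof}

\subsection{A pointwise two-scale expansion}
Put
\[
\delta:=\nabla u^\ep-G,\qquad\delta':=D_pL(\nabla u^\ep,\tfrac\cdot\ep)-Q,\qquad\delta_*:=\min\{|\delta|,1\}.
\]

\begin{lemma}\label{l.point}
The pair $(\delta,\delta')$ is an error pair. For every $\eta\in(0,\frac12)$,
\begin{equation}\label{e.point}
\delta_*(x)\preceq\Big(\frac\lambda{\lambda+\varrho(x)}\Big)^{1-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Lemma~\ref{l.pairs} for $j=0$, and put $\tilde u:=\bar u+\Psi$. By that lemma and~\eqref{e.const}, $\nabla\tilde u-G\preceq\lambda$ and
\[
\nabla\cdot\big(D_pL(\nabla\tilde u,\tfrac\cdot\ep)+\mathbf r\big)=0\quad\text{in }U,\qquad\text{with }\mathbf r\preceq\lambda.
\]
So $z:=u^\ep-\tilde u$ solves a linear, uniformly elliptic equation with right side $\nabla\cdot\mathbf r$ and boundary values $-\Psi$. Since $\|\nabla((1-\zeta)\Psi)\|_{L^2(U)}\preceq\lambda^{1/2}$, the energy estimate gives $\|\delta\|_{L^2(U)}\preceq\lambda^{1/2}$. The other conditions on an error pair follow from the global Meyers estimate for $u^\ep$ and Lemma~\ref{l.pairs}.

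Fix $x\in U$, and write $\varrho=\varrho(x)$ and $N:=\varrho/\lambda\leq1/\lambda$. In proving~\eqref{e.point} we may assume that $N$ is larger than any given constant.

\step{1} We show that $\|z\|_{L^\infty(B_\varrho(x))}\preceq\lambda N^\eta$.

Write $z=z_0+z_1$, where $z_0\in H^1_0(U)$ and $z_1$ solves the homogeneous equation. De Giorgi's estimate gives $\|z_0\|_{L^\infty(U)}\leq C\|\mathbf r\|_{L^{2d}(U)}\preceq\lambda$. Let $x_0\in\partial U$ be a point nearest to $x$, and split the boundary values of $z_1$ dyadically around $x_0$. The maximum principle and the boundary H\"older estimate give, for some $\beta>0$,
\[
\|z_1\|_{L^\infty(B_\varrho(x))}\leq C\sum_{j\geq1}2^{-j\beta}\sup_{\partial U\cap B_{2^j\varrho}(x_0)}|\Psi|.
\]
We have $\Psi\preceq\lambda$ and $\nabla\Psi\preceq1$ in $B_3$. By~\eqref{e.sup}, the supremum is $\preceq\lambda(2^jN)^{\eta'}$ for any $\eta'>0$. Take $\eta'<\min\{\eta,\beta\}$.

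\step{2} We compare $u^\ep$ with a corrector through a chain of exact solutions. All balls are centered at $x$.

Put $r_j:=2^{-j}\varrho$ for $1\leq j\leq n$, where $n\geq1$ is the first index with $r_n\leq\lambda^{1-\eta}$. Then $r_n\geq\frac12\lambda N^\eta\geq2\ep$. Put also $r_0:=r_1$ and $r_{n+1}:=r_n$. For $1\leq j\leq n$, let $v_j$ solve the equation of $u^\ep$ in $B_{r_j}$ with boundary values $\tilde u$. Let $v_0:=u^\ep$ and $v_{n+1}:=\ep u_{\xi(x)}(\cdot/\ep)$, and set
\[
e_j:=\|\nabla v_j-\nabla\tilde u\|_{\uL^2(B_{r_j})}.
\]
Step 1 and the Caccioppoli inequality give $e_0\preceq N^{\eta-1}$. The energy estimate gives $e_j\preceq\lambda$ for $1\leq j\leq n$. The Lipschitz dependence of $G_\xi$ on $\xi$ gives $e_{n+1}\preceq\lambda+r_n$. Since $n\leq C(1+|\log\lambda|)$, we obtain $\sum_je_j\preceq N^{\eta-1}$. It follows that
\[
Z:=\sum_{j=0}^{n+1}e_j+\sum_{j=1}^n\Big(r_j^{-1}\|\Psi\|_{\uL^2(B_{2r_j})}+\|\mathbf r\|_{\uL^2(B_{2r_j})}\Big)\preceq N^{-\eta}.
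\]

On $\{Z\leq1\}$, the Caccioppoli inequality bounds $\|\nabla\tilde u\|_{\uL^2(B_{r_j})}$, and hence $\|\nabla v_j\|_{\uL^2(B_{r_j})}$, by a deterministic constant. We may then apply~\eqref{e.lip}, rescaled and centered at $x$, to $v_j$ and $v_{j+1}$ in $B_{r_{j+1}}$. Summing over $j$ gives
\[
|\nabla u^\ep(x)-\nabla v_{n+1}(x)|\leq C\Y\sum_je_j\preceq N^{\eta-1}.
\]
Also $\nabla v_{n+1}(x)-G(x)\preceq\ep$. On $\{Z>1\}$ we use $\delta_*\leq Z^{1/\eta}\preceq N^{-1}$. This proves~\eqref{e.point}.
\end{proof}

For every field $X\preceq1$, Lemma~\ref{l.point} and~\eqref{e.trace} give $\|\delta_*XF\|_{L^2(U)}\preceq\lambda^{1/2}$, uniformly over $\|F\|_{H^1(U)}\leq1$. By the Cauchy--Schwarz inequality, for every error pair,
\begin{equation}\label{e.quad}
|X'|\leq\delta_*|X||D|\quad\implies\quad X'\simeq0.
\end{equation}

\subsection{Proof of Theorem~\ref{t.main}}
We will use the following duality argument twice:
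\begin{equation}\label{e.dual}
z\in H^1_0(U),\quad\nabla\cdot(\bar A\nabla z+X)=0,\quad X\in L^2(U)\quad\implies\quad\|\nabla z\|_*\leq C\|X\|_*.
\end{equation}
Indeed, given $F\in H^1(U)$, let $v\in H^1_0(U)$ solve $\nabla\cdot\bar A\nabla v=\nabla\cdot F$. Then $\|v\|_{H^2(U)}\leq C\|F\|_{H^1(U)}$ and $\int F\cdot\nabla z=-\int X\cdot\nabla v$.

\step{1} The nonlinear equation. By~\eqref{e.const} and (S$_1$),
\begin{equation}\label{e.taylor}
|\delta'-A\delta|\leq C\delta_*|\delta|+O(\ep).
\end{equation}
Hence~\eqref{e.dc2} and~\eqref{e.quad} give $\delta'-\bar A\delta\simeq0$. By Lemma~\ref{l.pairs}, $G\simeq\nabla\bar u$ and $Q\simeq D\Lh(\nabla\bar u)$. Therefore
\[
X:=D_pL(\nabla u^\ep,\tfrac\cdot\ep)-D\Lh(\nabla\bar u)-\bar A\nabla(u^\ep-\bar u)\simeq0.
\]
By~\eqref{e.dual}, $\nabla u^\ep\simeq\nabla\bar u$. It follows that $\Err_0(\ep)\preceq\lambda$ and $\delta\simeq0$.

\step{2} We show that
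\[
D:=\nabla w^\ep-P\nabla\bar w,\qquad D':=A^\ep\nabla w^\ep-S\nabla\bar w
\]
form an error pair.

Let $\Psi_i,T_i$ be the potentials of the pair $(Pe_i,Se_i)$, and put $\tilde w:=\bar w+\zeta\sum_i\Psi_i\partial_i\bar w$. By Lemma~\ref{l.pairs}, the two fields
\[
\nabla\tilde w-P\nabla\bar w\qquad\text{and}\qquad S\nabla\bar w-\Big(\bar A\nabla\bar w+\nabla\cdot\sum_iT_i\partial_i\bar w\Big)
\]
are $\preceq\lambda^{1/2}$ in $L^2(U)$. The field in parentheses is divergence-free. Since $|A^\ep-A|\leq C\delta_*$, we also have $\|(A^\ep-A)P\|_{L^2(U)}\preceq\lambda^{1/2}$. By~\eqref{e.const}, $A^\ep\nabla\tilde w$ is thus within $\preceq\lambda^{1/2}$ of a divergence-free field in $L^2(U)$. As $w^\ep-\tilde w\in H^1_0(U)$, the energy estimate gives $\|(D,D')\|_{L^2(U)}\preceq\lambda^{1/2}$. The other conditions follow from the global Meyers estimate, Lemma~\ref{l.pairs} and the $W^{2,q}$ bound on $\bar w$.

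\step{3} We reduce the theorem to the claim that
\begin{equation}\label{e.last}
P^t(A^\ep-A)P\simeq0.
\end{equation}
By~\eqref{e.const}, $D'-AD=(A^\ep-A)(P\nabla\bar w+D)+O(\ep)$. Lemma~\ref{l.pairs}, \eqref{e.dc2} and~\eqref{e.quad} give
\[
(A^\ep-\bar A)\nabla w^\ep=(S-\bar AP)\nabla\bar w+(D'-\bar AD)\simeq P^t(A^\ep-A)P\nabla\bar w.
\]
So~\eqref{e.last} implies $(A^\ep-\bar A)\nabla w^\ep\simeq0$. Then~\eqref{e.dual} gives $\nabla w^\ep\simeq\nabla\bar w$, and therefore $A^\ep\nabla w^\ep\simeq\bar A\nabla\bar w$. That is, $\Err_1(\ep)\preceq\lambda$.

\step{4} Proof of~\eqref{e.last}. The left side is bounded by $C\delta_*|P|^2$. By~\eqref{e.point} and~\eqref{e.trace} with $i=1$, its $\|\cdot\|_*$ norm is $\preceq\lambda^{1-\eta}$ for every $\eta>0$. This proves~\eqref{e.last} in case (i).

In case (ii) we need a cancellation, which comes from the correctors of order two. Let $(V,W)$ be the pair for the derivative $\partial_{\xi_i}\partial_{\xi_j}$. Differentiating the identity $Q_\xi=D_pL(G_\xi,\cdot)$ twice gives
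\[
D^3_pL(G,\tfrac\cdot\ep)[Pe_i,Pe_j]=W-AV+O(\ep).
\]
Also $|A^\ep-A-D^3_pL(G,\frac\cdot\ep)\delta|\leq C\delta_*|\delta|$. Using~\eqref{e.quad}, \eqref{e.taylor} and~\eqref{e.dc}, and noting that $\bar V=0$, we find
\[
Pe_i\cdot(A^\ep-A)Pe_j\simeq W\cdot\delta-V\cdot A\delta\simeq W\cdot\delta-V\cdot\delta'\simeq\bar W\cdot\delta.
\]
The field $\bar W$ is Lipschitz, and $\delta\simeq0$ by Step 1. This proves~\eqref{e.last} and completes the proof of the theorem.\qed

\section{Examples with a slow rate}\label{s.lower}

We prove Theorem~\ref{t.lower}. In both examples a boundary layer shifts the local slope of $u^\ep$ by an amount of order $\ep$, and the linearized coefficients respond to this shift by more than $\ep^\beta$.

\begin{proof}[Proof of Theorem~\ref{t.lower}]
\step{1} The construction. In case (a), put $K:=1$ and $\nu:=\beta_0:=\gamma$. In case (b), put $\nu:=2$ and choose $1<K<\sqrt\Lambda$ with $\beta_0:=2/(K-1)<\beta$. In both cases choose $q>2$ with $\beta_0/(1-2/q)<\beta$.

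Define $F:\R^2\to\R^2$ by $F(z+x):=z+x(4|x|)^{1/K-1}$ for $z\in\Z^2$ and $|x|<\frac14$, and by $F(x):=x$ elsewhere. This map is quasiconformal, and $F(x)-x$ is periodic. The singular values of $DF$ lie between $\kappa/K$ and $\kappa:=|DF|$. The matrix
\[
\a:=(\det DF)\,DF^{-1}DF^{-t}
\]
has eigenvalues in $[1/K,K]$, and the change of variables $F$ transforms $\nabla\cdot\a\nabla$ into the Laplacian. We have $\a\nabla F_1=(\partial_2F_2,-\partial_1F_2)$, and similarly for $F_2$. So the homogenized matrix of $\a$ is $I_2$.

Let $\omega(t):=(t^2/(1+t^2))^{\nu/2}$, and define $H$ by $H(0)=0$ and $DH(p)=\omega(|p|)p$. Then $\omega(|p|)I_2\leq D^2H(p)\leq3\omega(|p|)I_2$. With $\theta(x):=\sin(2\pi x_1)$ and a small $\tau>0$, set
\[
L(p,x):=K\Big(\tfrac12(p-\nabla\theta)\cdot\a(p-\nabla\theta)+\tau H(p-\nabla\theta)\Big).
\]
For small $\tau$, this Lagrangian has all the regularity and ellipticity claimed in the theorem.

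The periodic cell formula gives $\Lh(\xi)\geq\frac K2|\xi|^2$, since $H\geq0$. The competitor $\theta+\xi\cdot F$ and dominated convergence give $\Lh(\xi)\leq\frac K2|\xi|^2+o(|\xi|^2)$. So $D^2\Lh(0)=KI_2$, $\bar u=0$ and $\bar w=x_1$.

Let $U$ be the square $(0,\frac12)^2$ with its corners smoothly rounded, and let $\ep\to0$ with $\frac1{2\ep}\in\Z+\frac14$. Put
\[
v:=\theta(\cdot/\ep)-u^\ep/\ep,\qquad m:=\omega(\ep|\nabla v|),\qquad y:=\ep F(\cdot/\ep).
\]
From now on $\a$ and $\kappa$ are evaluated at $x/\ep$. We have
\[
\nabla\cdot(\a+\tau mI_2)\nabla v=0\quad\text{in }U,\qquad A^\ep=K(\a+\mathbf n),\qquad\tau mI_2\leq\mathbf n\leq3\tau mI_2.
\]
On $\partial U$ we have $|v|\leq1$, with $v=0$ on the left side and $v=1$ on the right side. By the maximum principle and the boundary H\"older estimate, $|v|\leq1$ in $U$, and there are fixed discs in $U$ on which $v\leq\frac14$ and $v\geq\frac34$, respectively. Fix a smooth convex domain $U'\Subset U$ containing their closures, and $\zeta\in C^\infty_c(U)$ equal to $1$ near $\overline{U'}$. Define
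\[
M:=\int_U\zeta^2m\det Dy\,dx.
\]

\step{2} We show that $M\leq Ce$, where $e:=\Err_1(\ep)+\ep$.

The fields $(\a+\mathbf n)\nabla w^\ep$ and $\a\nabla y_1=(\partial_2y_2,-\partial_1y_2)$ are divergence-free and bounded in $L^2(U)$, and $|y-x|\leq C\ep$. Integrating by parts,
\begin{align*}
\int\zeta^2\nabla y_1\cdot(\a+\mathbf n)\nabla w^\ep&=\int\zeta^2e_1\cdot(\a+\mathbf n)\nabla w^\ep+O(\ep)=\int\zeta^2+O(e),\\
\int\zeta^2\a\nabla y_1\cdot\nabla w^\ep&=\int\zeta^2\partial_1w^\ep+O(\ep)=\int\zeta^2+O(e).
\end{align*}
Hence $\int\zeta^2\nabla y_1\cdot\mathbf n\nabla w^\ep=O(e)$. The function $z:=w^\ep-y_1$ satisfies $\|z\|_{L^2(U)}\leq Ce$ and $\nabla\cdot(\a\nabla z+\mathbf n\nabla w^\ep)=0$. Test this equation with $\zeta^2z$ and add the previous estimate:
\[
\int\zeta^2\big(\nabla z\cdot\a\nabla z+\nabla w^\ep\cdot\mathbf n\nabla w^\ep\big)\leq Ce.
\]
It follows that $\int\zeta^2m|\nabla y_1|^2\leq Ce$. The claim follows because $|\nabla y_1|^2\geq c\det Dy$.

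\step{3} We show that $M^{1-2/q}\geq c\,\ep^{\beta_0}$ for small $\ep$. We may assume that $M$ is small.

View $v$, $m$ and $\kappa$ as functions of $y$, and let $h$ denote $v$ in these coordinates. Then $\nabla\cdot(I_2+B)\nabla h=0$ with $0\leq B\leq K\tau mI_2$, and $\int_{U'}m\,dy\leq M$. If $\tau$ is small in terms of $K$ and $q$, the interior Meyers estimate gives $\|\nabla h\|_{L^q(U')}\leq C$. Write $h=h_0+h_1$, with $h_0$ harmonic in $U'$ and $h_1\in H^1_0(U')$. Since $m\leq1$,
\[
\|\nabla h_1\|^2_{L^2(U')}\leq C\int_{U'}m^2|\nabla h|^2\,dy\leq CM^{1-2/q}.
\]
As $M$ is small, the averages of $h_0$ on the two discs of Step 1 differ by at least $\frac14$. By the interior estimates for harmonic functions, $|\nabla h_0|\geq2c$ on some disc $U''\subseteq U'$ of radius $c$.

At each point of $U''$, either $|\nabla h_1|\geq c$ or $|\nabla h|\geq c$. In the second case $m\geq\omega(c\ep\kappa/K)$. Therefore
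\[
\int_{U''}\omega(c\ep\kappa/K)\,dy\leq M+CM^{1-2/q}\leq CM^{1-2/q}.
\]
In case (a), $\kappa=1$ and the left side is at least $c\ep^\gamma$. In case (b), $\kappa=(4|y/\ep-z|)^{1-K}$ near each lattice point $\ep z$. The set $\{\kappa\geq1/\ep\}$ thus fills a fraction $c\ep^{2/(K-1)}$ of every cell in the $y$ variable, and the integrand is at least $c$ there. In both cases the left side is at least $c\ep^{\beta_0}$.

\smallskip

Steps 2 and 3 give $\Err_1(\ep)+\ep\geq c\,\ep^{\beta_0/(1-2/q)}$. Since $\beta_0/(1-2/q)<\beta<1$, we conclude that $\Err_1(\ep)\geq\ep^\beta$ for all small $\ep$ in the sequence.
\end{proof}

\end{document}
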